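# The sharp Hölder exponent for Bernoulli's law and for the analyticity of steady water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weak solutions of the steady two-dimensional Euler equations with Hölder continuous velocity, no stagnation points, and no assumption on the vorticity. The critical exponent for such flows is
$$\alpha_*=7-4\sqrt3=0.0717\ldots$$
If the velocity is $C^\alpha$ with $\alpha>\alpha_*$, then Bernoulli's law holds and every streamline is real-analytic, including the free surface of a gravity wave. Both statements fail at $\alpha=\alpha_*$: every smooth even periodic function is the profile of a steady gravity wave with $C^{\alpha_*}$ velocity. This solves a problem of Varvaruca and Zarnescu and answers a question of Koch and Nadirashvili.

## 1. Introduction

Let $\mathbf u=(u,v)$ be the velocity in a frame moving with the wave. Let $P=p+gy$, where $p$ is the pressure and $g$ is the gravitational constant. The steady Euler equations, understood in the sense of distributions, are
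$$\operatorname{div}\mathbf u=0,\qquad \operatorname{div}(\mathbf u\otimes\mathbf u)+\nabla P=0. \tag{1.1}$$
Locally $\mathbf u=(\psi_y,-\psi_x)$, and the *streamlines* are the level curves of $\psi$. *Bernoulli's law* says that
$$B=P+\tfrac12|\mathbf u|^2$$
is constant along streamlines. For continuous flows with $\mathbf u\neq0$, this is equivalent to local conservation of energy, $\operatorname{div}(B\mathbf u)=0$.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Omega=\{(x,y):x\in\mathbb T,\ -d<y<\eta(x)\}$. A **$C^\alpha$ wave** consists of a profile $\eta\in C^{1,\alpha}(\mathbb T)$ with $\eta>-d$ and a solution $\mathbf u,P\in C^\alpha(\overline\Omega)$ of (1.1) such that
$$u>0\ \text{ in }\overline\Omega,\qquad v=0\ \text{ on }y=-d,\qquad v=u\eta',\ \ P=g\eta\ \text{ on }y=\eta(x).$$

### Previous results

Lewy [15] proved that irrotational waves without stagnation points have analytic profiles. For rotational waves, analyticity of the streamlines is due to Constantin and Escher [4]. Chen, Li and Wang [2] obtained analyticity of the free surface for Hölder continuous vorticity functions, and Escher and Matioc [10] for integrable ones. The most general result is that of Koch and Nadirashvili [14], who treat bounded velocities.

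All these theorems concern formulations in which Bernoulli's law is built in. For weak solutions of (1.1) itself, the best known result is due to Varvaruca and Zarnescu [18]. Addressing a question arising from the work of Constantin and Strauss [5], they proved Bernoulli's law for $C^\alpha$ waves with $\alpha>1/3$. They showed that the velocity, stream function and height formulations are equivalent in that range, and left $\alpha\le1/3$ as an open problem. Koch and Nadirashvili [14, §2.1] asked whether every bounded weak solution of (1.1) with $\inf u>0$ satisfies Bernoulli's law.

The number $1/3$ is Onsager's exponent, which is sharp for time-dependent flows [6, 11, 12]. In the steady case, convex integration has produced $L^\infty$ solutions in dimensions two and higher [3], and Hölder continuous solutions in dimension three [9]. I know of no earlier continuous steady planar flow that violates Bernoulli's law.

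### New results

**Theorem 1.** *Let $\alpha>\alpha_*=7-4\sqrt3$.*

*(a) Let $\mathbf u,P\in C^\alpha$ solve (1.1) in an open subset of the plane on which $\mathbf u\ne0$. Then Bernoulli's law holds and the streamlines are real-analytic.*

*(b) The profile of every $C^\alpha$ wave is real-analytic.*

**Theorem 2.** *Let $g\in\mathbb R$, and let $\eta\in C^\infty(\mathbb T)$ be any even function with $\eta>-d$. Then there is a $C^{\alpha_*}$ wave with profile $\eta$. If $\eta$ is not analytic, this wave violates Bernoulli's law.*

The two theorems cover every Hölder exponent, including the critical one.

**Corollary 3.** *(a) The three weak formulations of the water wave problem in [18] are equivalent if and only if $\alpha>\alpha_*$.*

*(b) There are doubly periodic $C^{\alpha_*}$ solutions of (1.1) with $\min u>0$ and $\operatorname{div}(B\mathbf u)\ne0$. In particular, the question of Koch and Nadirashvili has a negative answer.*

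### Origin of the exponent

The pressure and the direction of the flow are more regular than its speed. Suppose they are $C^\beta$. The momentum balance between two nearby streamlines then improves the regularity of the speed along the flow. An approximate Cauchy–Riemann system converts this into an improvement of $\beta$, provided that
$$\beta<\frac{2\alpha}{1+\alpha-2\beta}.$$
Bernoulli's law follows once $\beta>1/2$. The inequality holds for all $\beta\le1/2$ exactly when $(1+\alpha)^2<16\alpha$, that is, when $\alpha>\alpha_*$.

The construction for Theorem 2 runs this mechanism backwards. Oscillations of the speed remove an error in the normal stress, and oscillations of pressure and direction remove the resulting error in the shear stress. The frequencies are governed by a recursion with characteristic polynomial $4\alpha b^2-(1+\alpha)b+1$. For $0<\alpha<1$ its roots are real exactly when $\alpha\le\alpha_*$.

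Sections 2 and 3 prove Theorem 1. Sections 4 and 5 prove Theorem 2 and Corollary 3. Auxiliary notation is local to each section.

## 2. Streamline coordinates and analyticity

Let $\mathbf u,P\in C^\alpha$ solve (1.1). Near a point where $\mathbf u\ne0$ we may rotate the axes so that $u>0$. Then $(x,y)\mapsto(x,s)=(x,\psi)$ is a local $C^{1,\alpha}$ diffeomorphism, with inverse $y=h(x,s)$. For a wave it maps $\overline\Omega$ onto a strip $\mathbb T\times[0,s_1]$. Put
$$\tau=1/u=h_s,\qquad \theta=v/u=h_x,\qquad m=u+P\tau .$$
The momentum equations say that the continuous one-forms $v\,d\psi-P\,dx$ and $u\,d\psi+P\,dy$ have local $C^1$ primitives. Since $dy=\theta\,dx+\tau\,ds$, system (1.1) is equivalent to
$$\tau_x=\theta_s,\qquad v_x=-P_s,\qquad m_x=(P\theta)_s. \tag{2.1}$$
In the same way, $\operatorname{div}(B\mathbf u)=0$ is equivalent to $B_x=0$.

Suppose that $B=B(s)$. The second equation of (2.1) is then the height equation
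$$\operatorname{div}\big(\nabla\mathcal L(\nabla h)+B(s)e_2\big)=0,\qquad \mathcal L(\xi)=\frac{1+\xi_1^2}{2\xi_2}. \tag{2.2}$$
The Hessian of $\mathcal L$ is positive definite for $\xi_2>0$. For a wave we have, more precisely,
$$\iint\big(\nabla\mathcal L(\nabla h)+Be_2\big)\cdot\nabla\zeta=g\int_{s=s_1}h\zeta \tag{2.3}$$
for all $C^1$ functions $\zeta$ that vanish on the bed $s=0$.

The next result is essentially known [10, 14]. We include a short proof by the parameter trick of Angenent [1]; compare [4].

**Proposition 4.** *Let $0<\alpha<1$, $B=B(s)\in C^\alpha$, $h\in C^{1,\alpha}$ and $\inf h_s>0$. Suppose that $h$ solves (2.2) in a disc, or (2.3) in the closed strip. Then $h(\cdot,s)$ is analytic for each $s$, and $\partial_x\nabla h$ is continuous.*

*Proof.* Consider the strip. Fix $x_0$ and $0<\alpha'<\alpha$. Take smooth cutoffs $\chi(x)$ and $\chi_1(x)$, with values in $[0,1]$ and supported in a short interval $I$, such that $\chi=1$ near $x_0$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Put
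$$X_t(x,s)=(x+t\chi,s),\qquad A_t=(DX_t)^{-T},\qquad j_t=\det DX_t.$$
By a change of variables, $k=h\circ X_t$ satisfies $\mathcal F(t,k)=0$, where
$$\mathcal F(t,k)[\zeta]=\iint\big(\nabla\mathcal L(A_t\nabla k)+Be_2\big)\cdot A_t\nabla\zeta\;j_t-g\int_{s=s_1}\big(\chi_1k+(1-\chi_1)h\big)\zeta\,j_t .$$
Let $k$ range over the $C^{1,\alpha'}$ functions that equal $h$ on the bed. Near $(0,h)$, the map $\mathcal F$ is analytic with values in the space of functionals $\zeta\mapsto\iint f\cdot\nabla\zeta$, $f\in C^{\alpha'}$, with the quotient norm. This space contains the boundary terms, because $\int_{s=s_1}\varphi\zeta=\iint\varphi(x)\zeta_s$.

The quadratic form of $D_k\mathcal F(0,h)$ is
$$\iint D^2\mathcal L(\nabla h)[\nabla\zeta,\nabla\zeta]-g\int_{s=s_1}\chi_1\zeta^2.$$
By the $L^4$ trace inequality, the last term is $O(|I|^{1/2}\|\nabla\zeta\|_2^2)$. So the form is coercive if $I$ is short. The Lax–Milgram lemma and Schauder theory for Dirichlet and conormal problems in divergence form [16] show that $D_k\mathcal F(0,h)$ is an isomorphism.

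The curve $t\mapsto h\circ X_t$ is continuous in $C^{1,\alpha'}$. By the implicit function theorem it is analytic near $t=0$. For $x$ near $x_0$ it equals $h(x+t,s)$, and both claims follow.

In a disc, use a compactly supported cutoff $\chi(x,s)$, prescribe Dirichlet data on the whole boundary, and omit the boundary term. ∎

## 3. Bernoulli's law above the critical exponent

Let $u>0$, $\theta$, $P$ be a $C^\alpha$ solution of (2.1) in an open rectangle. Decreasing $\alpha$ if necessary, we assume $\alpha_*<\alpha<1/4$. All estimates in this section hold on compact subsets and for small $\varepsilon$. Write
$$\Delta f(x,s)=f(x+\ell,s)-f(x,s),\qquad f_\delta(x,s)=\frac1\delta\int_s^{s+\delta}f(x,s')\,ds'.$$
Averaging between two streamlines is analogous to Dafermos's treatment of continuous solutions of scalar balance laws [7].

For $\alpha\le\beta\le2/3$ and $0<\kappa<1$, we say that **$H(\beta,\kappa)$ holds** if $\theta,P\in C^\beta_{\rm loc}$ and
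$$|\Delta u_\delta|\lesssim\varepsilon^\beta+\varepsilon\delta^{-\kappa}\qquad\text{whenever }0<\ell,\delta\le\varepsilon. \tag{3.1}$$
Clearly $H(\alpha,\kappa)$ holds for every $\kappa$. From now on $0<\ell,\delta\le\varepsilon$, and
$$\gamma(\kappa)=\min\Big\{\frac{2\alpha}{\alpha+\kappa},\frac23\Big\}.$$

**Lemma 5.** *Assume $H(\beta,\kappa)$. If $G$ is bounded in $C^\alpha$ as a function of $s$, then*
$$|(G\Delta u)_\delta-G_\delta\,\Delta u_\delta|\lesssim\varepsilon^{\alpha+\beta}+\varepsilon^{\gamma(\kappa)}.$$

*Proof.* We may replace $\kappa$ by $\max\{\kappa,2\alpha\}$. Let $E_j$ denote averaging on each of the $2^j$ equal subintervals of $[s,s+\delta]$, which have length $\delta_j=2^{-j}\delta$. Put $d_j=E_{j+1}-E_j$. By orthogonality, the expression to be estimated is the sum over $j\ge0$ of the means of $d_jG\cdot d_j\Delta u$. We have
$$|d_jG|\lesssim\delta_j^\alpha,\qquad |d_j\Delta u|\lesssim\min\{\delta_j^\alpha,\ \varepsilon^\beta+\varepsilon\delta_j^{-\kappa}\}.$$
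So the sum is $\lesssim\varepsilon^{\alpha+\beta}+\sum_j\min\{\delta_j^{2\alpha},\varepsilon\delta_j^{\alpha-\kappa}\}$. Splitting the last sum at $\delta_j=\varepsilon^{1/(\alpha+\kappa)}$ gives two geometric series, each $\lesssim\varepsilon^{2\alpha/(\alpha+\kappa)}$. ∎

We will apply the lemma to the identities
$$\Delta\tau=-\tau(x,\cdot)\,\tau(x+\ell,\cdot)\,\Delta u,\qquad \Delta v=\theta(x+\ell,\cdot)\,\Delta u+u\,\Delta\theta. \tag{3.2}$$

**Lemma 6 (transport step).** *Assume $H(\beta,\kappa)$ and $\beta\le\gamma(\kappa)$. Suppose that $\theta,P\in C^{\beta'}_{\rm loc}$ with $\beta\le\beta'\le2/3$. Then $H(\beta',\kappa')$ holds for every $\kappa'\in(0,1)$ with $\kappa'\ge\max\{1-2\beta,\ \kappa-\alpha^2\}$.*

*Proof.* By Lemma 5 and (3.2), the functions $\tau$ and $v$ also satisfy (3.1).

By (2.1), the functions $\tau_\delta$, $v_\delta$, $m_\delta$ are $C^1$ in $x$. Their $x$-derivatives are the difference quotients in $s$, with step $\delta$, of $\theta$, $-P$, $P\theta$. Hence $|\partial_x\tau_\delta|+|\partial_xv_\delta|\lesssim\delta^{\beta-1}$ and
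$$\partial_xm_\delta=P\,\partial_x\tau_\delta-\theta\,\partial_xv_\delta+O(\delta^{2\beta-1}).$$
Fix $s$ and define
$$I(a,b)=\int_a^b\Big[(P-P(a))\,\partial_x\tau_\delta-(\theta-\theta(a))\,\partial_xv_\delta\Big]dx.$$
With $P_0=P(x,s)$ and $\theta_0=\theta(x,s)$, we obtain
$$\Delta(m-P_0\tau+\theta_0v)_\delta=I(x,x+\ell)+O(\ell\delta^{2\beta-1}). \tag{3.3}$$

We estimate $I$ by bisection, as in Young's integration theory [19]. For $a<c<b$,
$$I(a,b)-I(a,c)-I(c,b)=(P(c)-P(a))(\tau_\delta(b)-\tau_\delta(c))-(\theta(c)-\theta(a))(v_\delta(b)-v_\delta(c)). \tag{3.4}$$
Bisect $[x,x+\ell]$ until the pieces have length at most $\delta$. The final pieces contribute $O(\ell\delta^{2\beta-1})$ in total. For each dyadic length $l=2^{-j}\ell>\delta$ there are $\ell/l$ bisections, each costing $O(l^\beta(l^\beta+l\delta^{-\kappa}))$. Since $l^{2\beta-1}\le l^{-\kappa'}$, the right side of (3.3) is $O(\varepsilon\delta^{-\kappa'}+\varepsilon^{1+\beta}\delta^{-\kappa})$.

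On the left side of (3.3),
$$m-P_0\tau+\theta_0v=(1+\theta_0^2)u+(P-P_0)\tau+\theta_0(\theta-\theta_0)u,$$
and the last two terms are $O(\varepsilon^{\beta'})$ at all points involved. Thus
$$|\Delta u_\delta|\lesssim\varepsilon^{\beta'}+\varepsilon\delta^{-\kappa'}+\varepsilon^{1+\beta}\delta^{-\kappa}.$$
If $\delta\ge\delta_0:=\varepsilon^{1/\alpha}$, then $\varepsilon^\beta\le\delta^{\alpha^2}$, so the last term is at most $\varepsilon\delta^{-\kappa'}$. If $\delta<\delta_0$, use the estimate for $\delta_0$ together with $|\Delta u_\delta-\Delta u_{\delta_0}|\lesssim\delta_0^\alpha=\varepsilon$. ∎

**Lemma 7 (elliptic step).** *Assume $H(\beta,\kappa)$ with $\kappa\le1-\beta$, and let $0<\nu_0\le\min\{\alpha,\gamma(\kappa)-\beta\}$. Then $\theta,P\in C_{\rm loc}^{\beta+\alpha\nu_0/18}$.*

*Proof.* Fix a point $z_0$, and denote values at $z_0$ by the subscript $0$. Consider rectangles $R=[x,x+\ell]\times[s,s+\delta]$ inside the square of side $\varepsilon$ centred at $z_0$. Write $f\approx f'$ if $\delta\,|(f-f')_\delta|\lesssim\varepsilon^{1+\beta+\nu_0}$ for all such rectangles.

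Since $\kappa\le1-\beta$, estimate (3.1) gives $\delta|\Delta u_\delta|\lesssim\varepsilon^{1+\beta}$. The coefficients in (3.2) are constant up to $O(\varepsilon^\alpha)$. Lemma 5 therefore yields
$$\Delta\tau\approx-\tau_0^2\Delta u,\qquad\Delta v\approx\theta_0\Delta u+u_0\Delta\theta. \tag{3.5}$$
By (2.1),
$$\big(u+\theta_0v+(P-P_0)\tau\big)_x=\big((P-P_0)(\theta-\theta_0)\big)_s .$$
The integral of the right side over $R$ is $O(\varepsilon^{1+2\beta})$. Hence $\Delta u+\theta_0\Delta v+\tau_0\Delta P\approx0$, and so
$$(1+\theta_0^2)\Delta u\approx-u_0\theta_0\Delta\theta-\tau_0\Delta P. \tag{3.6}$$
Set
$$Z=\theta+i\tau_0^2P,\qquad c=\frac{\tau_0}{\theta_0+i}.$$
Substituting (3.6) into (3.5) gives $\Delta\tau-i\tau_0^2\Delta v\approx c\,\Delta Z$. Also $Z_s=(\tau-i\tau_0^2v)_x$ by (2.1).

The function $\widehat Z(z)=\varepsilon^{-\beta}(Z(z_0+\varepsilon z)-Z(z_0))$ is bounded in $C^\beta([-\frac12,\frac12]^2)$. We have shown that
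$$\Big|\iint_{R}(\partial_s-c\,\partial_x)\widehat Z\Big|\lesssim\varepsilon^{\nu_0}$$
for every axis-parallel rectangle $R$ in this square, the integral being read as a boundary integral.

Let $\widehat Z^t$ be the moving average of $\widehat Z$ over squares of side $t=\varepsilon^{\nu_0/3}$. Then
$$|\widehat Z^t-\widehat Z|\lesssim t^\beta,\qquad|(\partial_s-c\,\partial_x)\widehat Z^t|\lesssim\varepsilon^{\nu_0}t^{-2}=t.$$
Since $\operatorname{Im}c$ is bounded away from zero, $\partial_s-c\,\partial_x$ is a nonzero multiple of the Cauchy–Riemann operator in the variable $x+cs$. Subtracting a Cauchy transform, we find that on $[-\frac14,\frac14]^2$ the function $\widehat Z$ is within $O(\varepsilon^{\nu_1})$ of a bounded holomorphic function of $x+cs$, where $\nu_1=\alpha\nu_0/3$.

That holomorphic function is uniformly Lipschitz near the origin. Therefore
$$|Z(z)-Z(z_0)|\lesssim\varepsilon^{\beta+\nu_1}\qquad\text{if }|z-z_0|\le\varepsilon^{1+\nu_1}.$$
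So $\theta$ and $P$ are locally Hölder continuous with exponent $(\beta+\nu_1)/(1+\nu_1)\ge\beta+\nu_1/6$. ∎

**Proof of Theorem 1.** Put $\kappa_\beta=\max\{1-2\beta,\alpha/3\}$. Because $\alpha>\alpha_*$,
$$\beta(1+\alpha-2\beta)\le\frac{(1+\alpha)^2}8<2\alpha.$$
Hence there is $\nu_0\in(0,\alpha]$ with $\gamma(\kappa_\beta)\ge\beta+\nu_0$ for all $\beta\in[\alpha,\frac12]$. Let $\nu=\alpha\nu_0/18$.

Suppose that $H(\beta,\kappa_\beta)$ holds for some $\beta\in[\alpha,\frac12]$. Lemma 7 gives $\theta,P\in C^{\beta+\nu}_{\rm loc}$. Lemma 6 then gives $H(\beta+\nu,\kappa_\beta)$. Since $\beta+\nu\le\gamma(\kappa_\beta)$ and $2\nu\le\alpha^2$, a second application of Lemma 6 gives $H(\beta+\nu,\kappa_{\beta+\nu})$.

Starting from $\beta=\alpha$, after finitely many steps we reach $H(\beta,\alpha/3)$ for some $\beta\in(\frac12,\frac23]$. Take $\varepsilon=\ell$ and $\delta=\ell^{1/\alpha}$ in (3.1). This gives
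$$|\Delta u|\lesssim\ell+\ell^\beta+\ell^{2/3}\lesssim\ell^\beta.$$
Thus $u$, $\tau$ and $v$ are $C^\beta$ in $x$, locally uniformly in $s$.

The right side of (3.4) is now $O(|b-a|^{2\beta})$, uniformly in $\delta$. As $2\beta>1$, bisecting indefinitely gives $|I(x,x+\ell)|\lesssim\ell^{2\beta}$. Letting $\delta\to0$ in (3.3), we obtain
$$\Delta m-P\Delta\tau+\theta\Delta v=O(\ell^{2\beta}).$$
After multiplication by $u$, the left side equals
$$u\Delta u+\Delta P+v\Delta v+O(\ell^{2\beta})=\Delta B+O(\ell^{2\beta}).$$
Hence $\Delta B=o(\ell)$, that is, $B_x=0$. For a wave, $B=B(s)$ holds up to the boundary by continuity. Proposition 4 now gives the analyticity statements. ∎

## 4. Convex integration at the critical exponent

We follow the general plan of Nash [17] and De Lellis–Székelyhidi [8]. Errors are absorbed to high order by an inner iteration in the spirit of Källén [13]. Working in a Gevrey class makes all losses logarithmic, which allows us to reach the endpoint.

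### 4.1 Subsolutions

Let $\eta$ be smooth. For $V\in\mathbb R^2$ write $V^\perp=(V_2,-V_1)$. Given a pair $z=(M,V)$, with $M$ a symmetric matrix and $V\ne0$, define the rational functions $P(z)$, $\rho(z)$, $S(z)$ by
$$M=P\,\mathrm{Id}+(1+\rho)\,V\otimes V+S\,(V\otimes V^\perp+V^\perp\otimes V).$$
In particular $S=MV\cdot V^\perp/|V|^4$.

A *state* is a field $z=(D^2\varphi,\nabla\psi)$ with $\varphi,\psi\in C^\infty(\overline\Omega)$. Here $\varphi$ plays the role of an Airy stress function. A *perturbation* is a state whose potentials $\varphi,\psi$ have compact support in $\Omega$.

If $\rho=S=0$ and $\mathbf u=V^\perp$, then $\operatorname{cof}M=\mathbf u\otimes\mathbf u+P\,\mathrm{Id}$. Cofactor matrices of Hessians are divergence free. So any uniform limit of states that satisfies $V\neq0$ and $\rho=S=0$ gives a weak solution of (1.1).

A *subsolution* is a state $\bar z=(D^2\bar\varphi,\nabla\bar\psi)$ such that
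$$\bar\psi_y>0,\quad S(\bar z)=0,\quad\bar\rho:=\rho(\bar z)\ge0\quad\text{in }\overline\Omega,\qquad\bar\rho=0\quad\text{on }\partial\Omega.$$

**Theorem 8.** *For every subsolution there are $\psi\in C^{1,\alpha_*}(\overline\Omega)$ and $P\in C^{\alpha_*}(\overline\Omega)$, with $\psi_y>0$, such that $\mathbf u=(\psi_y,-\psi_x)$ and $P$ solve (1.1), and*
$$(\psi,\nabla\psi,P)=(\bar\psi,\nabla\bar\psi,P(\bar z))\qquad\text{on }\partial\Omega.$$

The rest of this section proves Theorem 8. Define $a_*\in(0,1)$ and $\Pi_*$ by
$$a_*^2=\frac{1+\max\bar\rho}{3+\max\bar\rho},\qquad\Pi_*=\frac{1+a_*}{1-a_*}.$$
For $X\in\overline\Omega$, let
$$\mathcal K_X=\big\{\big(P(\bar z(X))\,\mathrm{Id}+V\otimes V,\ V\big):\ V=\Pi\,\nabla\bar\psi(X),\ \ \Pi_*^{-1}\le\Pi\le\Pi_*\big\}.$$
The union of these sets is compact, and on it $\rho=S=0$ and $V_2>0$.

Fix phases $\vartheta_\pm=\psi^\flat\pm x$, with $\psi^\flat$ a polynomial in $\cos x$, $\sin x$ and $y$, such that
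$$\nabla\vartheta_\pm\cdot\nabla\bar\psi>0,\qquad\pm\nabla\vartheta_\pm\cdot(\nabla\bar\psi)^\perp>0\qquad\text{in }\overline\Omega. \tag{4.1}$$
Any $\psi^\flat$ sufficiently $C^1$-close to a large multiple of $\bar\psi$ will do.

### 4.2 Parameters

Let $b=1+\sqrt3/2$. Then $4\alpha_*b^2=1$ and $(1+\alpha_*)b=2$. Set
$$L_n=b^n\sqrt n,\qquad\lambda_n=e^{L_n},\qquad\omega_n=L_n^3,\qquad\delta_n=n^{-4}\lambda_{n+1}^{-2\alpha_*}.$$
As $n\to\infty$,
$$\delta_n=\lambda_n^{-(2-\sqrt3)+o(1)},\qquad\delta_{n+1}=\lambda_n^{-1/2+o(1)}. \tag{4.2}$$
In particular $\delta_n\ge\lambda_n^{-1/3}$ for large $n$. The key estimate is
$$\omega_n^j\,\delta_n^{1/2}\,\frac{\lambda_n}{\lambda_{n+1}}=o(\delta_{n+1}^2)\qquad\text{for every fixed }j. \tag{4.3}$$
Indeed, the logarithm of the left side divided by $\delta_{n+1}^2$ is
$$L_n-(1+\alpha_*)L_{n+1}+4\alpha_*L_{n+2}+O(n)=b^n\big(\sqrt n-2\sqrt{n+1}+\sqrt{n+2}\big)+O(n).$$
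This tends to $-\infty$, because the bracket is asymptotic to $-\frac14n^{-3/2}$.

The iteration starts at a large index $n_0$. All constants below are independent of $n$ and $n_0$.

### 4.3 Gevrey estimates

A function $f$, possibly with values in a Banach space, **has frequency $\nu$** if
$$|D^jf|\le C^{j+1}(j!)^2\nu^j\qquad\text{for all }j\ge0.$$
Equivalently, $\|f\|_{C'\nu}\le C'$ for some constant $C'$, where
$$\|f\|_\nu=\sup_X\sum_{\kappa\in\mathbb N_0^2}\frac{|\partial^\kappa f(X)|}{\kappa!\,|\kappa|!\,\nu^{|\kappa|}}.$$
These norms decrease in $\nu$, and they are submultiplicative by the Leibniz rule. We use three further facts.

**(G1)** If $f$ has frequency $\nu$, so does $\nu^{-1}\nabla f$. If $\nu^{-1}\nabla f$ has frequency $\nu$ and $|D^jF|\le C^{j+1}(j!)^2$ on the range of $f$, then $F\circ f$ has frequency $\nu$.

After rescaling, this is the standard stability of Gevrey classes under differentiation and composition.

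**(G2)** For $J\ge1$, we have $\|\nabla f\|_{(1+1/J)\nu}\lesssim J^2\nu\|f\|_\nu$.

This follows term by term from $(j+1)^2(1+1/J)^{-j}\lesssim J^2$.

**(G3)** Let $f$ have compact support in $\Omega$ and frequency $\nu$. If $|f|\lesssim A$ with $\lambda_n^{-2}\le A\le1$, then $f/A$ has frequency $\omega_n\nu$.

To see this, put $J=\lceil L_n\rceil$. On any line, the Landau–Kolmogorov inequality gives
$$\|f^{(j)}\|_\infty\le2\|f\|_\infty^{1-1/J}\|f^{(jJ)}\|_\infty^{1/J}\lesssim A\,(CJ^2\nu)^j(j!)^2,$$
since $A^{-1/J}\le e^2$. Mixed derivatives are estimated by polarization.

Fix $\chi:\mathbb R\to[0,1]$ with $|\chi^{(j)}|\le C^{j+1}(j!)^2$, such that $\chi=0$ on $(-\infty,4]$ and $\chi=1$ on $[5,\infty)$. Like any nonnegative function with bounded second derivative, it satisfies $|\chi'|^2\lesssim\chi$.

Extend $\bar\varphi$ and $\bar\psi$ to smooth compactly supported functions on $\mathbb T\times\mathbb R$. Convolving them with a Gaussian of width $1/\lambda$ gives a state $\tilde z$, which we call the *$\lambda$-mollification* of $\bar z$. Put $\tilde\rho=\rho(\tilde z)$. On $\overline\Omega$ we have
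$$|\tilde z-\bar z|\lesssim\lambda^{-2},\qquad|D^2\tilde\rho|\lesssim1,$$
and $\tilde z$, $\tilde\rho$, $\nabla\tilde\rho$ have frequency $\lambda$.

### 4.4 Oblique waves change $S$

In this subsection $\lambda,\delta,\omega,L$ stand for $\lambda_n,\delta_n,\omega_n,L_n$, and $\tilde z$ is the $\lambda$-mollification. Put
$$r=\delta/\omega,\qquad\sigma=r\,\chi(2\tilde\rho/\delta).$$
Then $\sigma$ has compact support in $\Omega$. Both $\sigma$ and $\nabla\sigma$ have frequency $\lambda$, and
$$|\nabla\sigma|^2\lesssim\sigma/\delta,\qquad|D^2\sigma|\lesssim1/\delta. \tag{4.4}$$

**Lemma 9.** *There is $c_0>0$ such that the following holds for large $n$. Let $\nu\ge\lambda$. Let $z$ be a state of frequency $\nu$ with $\operatorname{dist}(z(X),\mathcal K_X)\le c_0$ for all $X$. Let $q$ have frequency $\nu$ and satisfy $\frac12\le|q|\le2$. Then there is a perturbation $w$ of frequency $\omega\nu$, supported in $\operatorname{supp}\sigma$, such that*
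$$|w|\lesssim r,\qquad|S(z+w)-S(z)-\sigma^2q|\lesssim\lambda^{-4/3}.$$

*Proof.* Let $\vartheta=\vartheta_\pm$ according to the sign of $q$. Put $\xi=\nabla\vartheta$ and $\mu=\lceil\omega\nu\rceil$.

*Step 1: an algebraic identity.* Let $(M,V)\in\mathcal K_X$ and write $\xi(X)=c_1V+c_2V^\perp$. By (4.1), $c_1>0$ and $c_2$ has the sign of $q$. For small numbers $A$ and $f$, direct computation gives
$$S(M+A\,\xi\otimes\xi,\ V+f\xi)=c_2\,\frac{A\big(c_1+f(c_1^2+c_2^2)\big)-f(1+c_1f)}{\big((1+c_1f)^2+c_2^2f^2\big)^2}. \tag{4.5}$$
The linear part is $c_2(c_1A-f)$. When it vanishes, the quadratic part equals $c_2^3f^2/c_1$.

*Step 2: the profile equation at one point.* Let $\mathcal A$ be the Banach algebra of real $2\pi$-periodic functions of $t$ with finite norm $\sum_je^{|j|}|\hat f_j|$. Let $\langle\cdot\rangle$ denote the mean in $t$, and let $\mathcal A_0$ be the subspace of functions with mean zero. For $U=(a,A)\in\mathbb R\times\mathcal A_0$, put
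$$EU=(A\,\xi\otimes\xi,\ a\cos t\;\xi).$$
Regard $\mathbf p=(z,\xi,q,\sigma)$ as a finite-dimensional parameter. Let $k$ be a further parameter, consisting of a symmetric matrix and a vector with entries in $\mathcal A_0$. Define
$$F=S\big(z+\sigma(EU+k)\big)-S(z),\qquad\mathcal G(\mathbf p,k,U)=\Big(\frac{F-\langle F\rangle}{\sigma},\ \frac{\langle F\rangle}{\sigma^2}-q\Big)\in\mathcal A_0\times\mathbb R.$$
The term of $F$ that is linear in $\sigma$ has mean zero. So $\mathcal G$ extends analytically across $\sigma=0$.

Consider the compact set of parameters with $\sigma=0$, $k=0$, $z\in\mathcal K_X$, $\xi=\xi(X)$ and $\frac12\le\pm q\le2$. On this set, by Step 1, the equation $\mathcal G=0$ reduces to
$$c_1A=a\cos t,\qquad\frac{c_2^3a^2}{2c_1}=q.$$
It has exactly one solution with $a>0$. At that solution $D_U\mathcal G$ is invertible: the first equation determines $A$ linearly, and the second then has nonzero derivative in $a$.

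The implicit function theorem gives a solution $U=\mathcal U(\mathbf p,k)$ that is analytic and bounded on a complex neighbourhood of this compact set, of fixed size. This size determines $c_0$. Thus
$$S\big(z+\sigma(E\,\mathcal U(\mathbf p,k)+k)\big)=S(z)+\sigma^2q. \tag{4.6}$$

*Step 3: the inner iteration.* Now let $\mathbf p=\mathbf p(X)$ be given by the data of the lemma. It has frequency $\nu$. Expand $\mathcal U(\mathbf p(X),k)$ in powers of $k$. By the Cauchy estimates and (G1), there is $C_1$ such that the $j$-th multilinear coefficient has $\|\cdot\|_{C_1\nu}$-norm at most $C^{j+1}$. By submultiplicativity, the map $k\mapsto\mathcal U(\mathbf p,k)$ is therefore bounded and Lipschitz on a small ball in the norm $\|\cdot\|_{\nu'}$. The radius and the constants are independent of $\nu'\ge C_1\nu$.

Introduce the vector of commuting operators
$$\mathcal D=\xi\,\partial_t+\mu^{-1}\big(\nabla_X+\nabla\log(1+\lambda\sigma)\big),$$
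where the last term acts by multiplication. By (G1), the function $\lambda^{-1}\nabla\log(1+\lambda\sigma)=\nabla\sigma/(1+\lambda\sigma)$ has frequency $\lambda$.

For $U(X)=(a,A)$, let $\Phi(X,\cdot)\in\mathcal A_0$ solve $\Phi_{tt}=A$. Define a linear operator $K$ by
$$\big(\mathcal D^2\Phi,\ \mathcal D(a\sin t)\big)=EU+KU.$$
The entries of $KU$ lie in $\mathcal A_0$. Put $J=\lceil L\rceil$ and $\nu_j=C_1\nu(1+1/J)^{2j}$, so that $\nu_j\lesssim\nu$ for $j\le J+2$. We have $J^2\nu/\mu\lesssim1/L$. After enlarging $C_1$ if necessary, (G2) gives
$$\|KU\|_{\nu_{j+1}}\lesssim L^{-1}\|U\|_{\nu_j}\qquad(0\le j\le J+1).$$

Define $U^0=\mathcal U(\mathbf p,0)$ and $U^{j+1}=\mathcal U(\mathbf p,KU^j)$. By induction, for large $n$ and $0\le j\le J$,
$$\|U^{j+1}\|_{\nu_{j+1}}\le C,\qquad\|U^{j+1}-U^j\|_{\nu_{j+1}}\le(C/L)^{j+1}.$$
Take $U=U^{J+1}$. It has frequency $\nu$, and $|KU-KU^J|\lesssim(C/L)^{J+1}\le\lambda^{-2}$. By (4.6), for all $X$ and $t$,
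$$S\big(z+\sigma(EU+KU)\big)=S(z)+\sigma^2q+O(\lambda^{-2}). \tag{4.7}$$

*Step 4: the perturbation.* With $a$ and $\Phi$ corresponding to this $U$, set
$$w=\Big(\mu^{-2}D^2\big[\sigma\,\Phi(X,\mu\vartheta)\big],\ \mu^{-1}\nabla\big[\sigma a\sin(\mu\vartheta)\big]\Big).$$
This is periodic in $x$ because $\mu$ is an integer. It has frequency $\mu$ by (G1), since functions in $\mathcal A$ are uniformly analytic in $t$.

Let $\mathbf e=\nabla\sigma/(1+\lambda\sigma)$. For any function $f(X,t)$,
$$\mu^{-1}\nabla\big[\sigma f(X,\mu\vartheta)\big]=\big(\sigma\mathcal Df+\mu^{-1}\mathbf e\,f\big)\big|_{t=\mu\vartheta}.$$
By (4.4), $|\mathbf e|^2\lesssim(\delta\lambda)^{-1}$ and $|\nabla\mathbf e|\lesssim\delta^{-1}$. Applying the identity once for the vector part of $w$ and twice for the matrix part, we get
$$w=\sigma(EU+KU)\big|_{t=\mu\vartheta}+O\big(\mu^{-1}(\delta\lambda)^{-1/2}+\mu^{-2}\delta^{-1}\big).$$
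Since $\delta\ge\lambda^{-1/3}$, the error is $O(\lambda^{-4/3})$. The lemma now follows from (4.7). ∎

### 4.5 Shear waves change $\rho$

**Lemma 10.** *Let $z=(M,\nabla\psi)$ be a state with $|\nabla\psi|\gtrsim1$, and let $0<A_0\le1$. Suppose that $z$ and the functions $\rho^+$ and $a/A_0$ have frequency $\nu$, that $0\le a\le a_*$, that $a$ has compact support in $\Omega$, and that*
$$(1+\rho^+)\,\frac{1+a^2}{1-a^2}=1+\rho(z). \tag{4.8}$$
*Then for every $\Lambda\ge\nu$ there is a perturbation $w$, supported in $\operatorname{supp}a$, such that $w/A_0$ has frequency $\Lambda$ and*
$$z+w=z^++O(A_0\nu/\Lambda).$$
*Here $z^+=(M^+,\Pi\nabla\psi)$ is a field with $\Pi_*^{-1}\le\Pi\le\Pi_*$ and*
$$P(z^+)=P(z),\qquad\rho(z^+)=\rho^+,\qquad S(z^+)=S(z)/\Pi^2.$$

*Proof.* We use the Poisson kernel
$$\Pi(a,t)=\frac{1-a^2}{1-2a\cos t+a^2},\qquad\langle\Pi\rangle=1,\qquad\langle\Pi^2\rangle=\frac{1+a^2}{1-a^2}.$$
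Let $\Gamma$ and $G$ be the periodic functions of $t$ with mean zero such that $\Gamma_t=\Pi-1$ and $G_{tt}=\Pi^2-\langle\Pi^2\rangle$. They are analytic in $(a,t)$ for $|a|<1$ and vanish at $a=0$. Put
$$w=\Big(\Lambda^{-2}D^2\big[(1+\rho^+)G(a,\Lambda\psi)\big],\ \Lambda^{-1}\nabla\big[\Gamma(a,\Lambda\psi)\big]\Big).$$
Factoring $a$ out of $G$ and $\Gamma$ and using (G1), we see that $w/A_0$ has frequency $\Lambda$. By the chain rule,
$$w=\Big((1+\rho^+)\big(\Pi^2-\langle\Pi^2\rangle\big)\nabla\psi\otimes\nabla\psi,\ (\Pi-1)\nabla\psi\Big)+O(A_0\nu/\Lambda),$$
where $\Pi=\Pi(a,\Lambda\psi)$. Let $z^+$ be $z$ plus the leading term. The stated values of $P$, $\rho$, $S$ follow from (4.8). ∎

We will always use the following choice. Given $\delta'>0$, and with $\rho=\rho(z)$, put
$$\chi^+=\chi(\tilde\rho/\delta'),\qquad\rho^+=\rho-(\chi^+)^2(\rho-\delta'),\qquad a=\chi^+\sqrt{\frac{\rho-\delta'}{2+\rho+\rho^+}}. \tag{4.9}$$
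Then (4.8) holds. In both applications below, $\rho\ge4\delta'$ on $\operatorname{supp}\chi^+$, $\rho=\tilde\rho$ wherever $\tilde\rho\le5\delta'$, and $|\tilde\rho-\bar\rho|=o(\delta')$. Consequently
$$\operatorname{supp}a\subset\{\bar\rho\ge3\delta'\},\qquad(1-o(1))\,\delta'\le\rho^+\le5\delta'\quad\text{on }\{\bar\rho\ge\delta'\}. \tag{4.10}$$

### 4.6 Proof of Theorem 8

Decrease $c_0$ so that $V_2$ has a positive lower bound within distance $c_0$ of the sets $\mathcal K_X$. For $n\ge n_0$ we construct perturbations $w_n$ such that $z_n=\bar z+w_n$ has the following properties:

1. $\operatorname{supp}w_n\subset\{\bar\rho\ge3\delta_n\}$.
2. $\|w_n\|_{\lambda_n}\le1+\sup|w_n|$.
3. $|S(z_n)|\le\delta_n^2\omega_n^{-3}$.
4. $\delta_n/2\le\rho(z_n)\le6\delta_n$ on $\{\bar\rho\ge\delta_n\}$.
5. $\operatorname{dist}(z_n(X),\mathcal K_X)\le c_0/2$ for all $X$.

We will also show that
$$|w_{n+1}-w_n|\lesssim\delta_n^{1/2},\qquad|\nabla(w_{n+1}-w_n)|\lesssim\delta_n^{1/2}\lambda_{n+1}. \tag{4.11}$$

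**The first step.** Let $n=n_0$ and $\nu=\lambda_n^{1/3}$, and let $\tilde z$ be the $\nu$-mollification. Apply Lemma 10 to $z=\tilde z$, using (4.9) with $\delta'=\delta_n$, and taking $A_0=1$ and $\Lambda=\lambda_n/\omega_n$.

The hypotheses hold for the following reasons. On its support, $a^2\le\tilde\rho/(2+\tilde\rho)\le a_*^2$. The function $t\mapsto(\delta')^{1/2}\chi(t)\sqrt{t-1}$ satisfies uniform Gevrey bounds for $t\lesssim1/\delta'$. Since $\delta'\ge1/\nu$, (G1) shows that $a$ and $\rho^+$ have frequency $\nu$.

Call the resulting perturbation $w_n$. The errors from Lemma 10 and from the mollification are $O(\omega_n\lambda_n^{-2/3})$. By (4.2), this is $o(\delta_n^2\omega_n^{-3})$. Together with (4.10), this gives properties 1, 3 and 4.

Since $w_n$ has frequency $\lambda_n/\omega_n$, the terms with $\kappa\ne0$ contribute $O(1/\omega_n)$ to $\|w_n\|_{\lambda_n}$. This gives property 2. Finally, by Lemma 10 the distance in property 5 tends to zero as $n_0\to\infty$.

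**The inductive step.** Assume properties 1–5 for $n$. We use the notation of §4.4 and write $\delta'=\delta_{n+1}$.

*Removing $S$.* The state $z^0=\tilde z+w_n$ has frequency $\lambda$, and $|z^0-z_n|\lesssim\lambda^{-2}$. Put
$$R=S(z^0)-S(\tilde z).$$
By property 1, $\sigma=r$ on $\operatorname{supp}R$. By property 3, $|R|\lesssim r^2/\omega$. By (G3), $R/r^2$ has frequency $\omega\lambda$.

Apply Lemma 9 to $z^0$ with $q=1$ and $\nu=\lambda$. Apply it again to the resulting state, with $q=-1-R/r^2$ and $\nu=\omega\lambda$. We obtain a state $z^1$ of frequency $\omega^2\lambda$ such that $|z^1-z^0|\lesssim r$ and
$$S(z^1)=S(z^0)-\frac{\sigma^2}{r^2}R+O(\lambda^{-4/3})=S(\tilde z)+O(\lambda^{-4/3})=O(\lambda^{-4/3}).$$
Let $\rho=\rho(z^1)$. The support conditions, property 4 and the fact that $r=o(\delta)$ give
$$z^1=\tilde z\ \text{ on }\{\tilde\rho<2\delta\},\qquad\delta/4\le\rho\le7\delta\ \text{ on }\{\bar\rho\ge\delta\}.$$

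*Reducing $\rho$.* Define $\rho^+$ and $a$ by (4.9). Then $\rho^+$ has frequency $\omega^2\lambda$. We claim that $a/\delta^{1/2}$ has frequency $\omega^3\lambda$. We check this on two relatively open sets that cover $\overline\Omega$.

- On $\{\tilde\rho>3\delta/2\}$ we have $\chi^+=1$ and $(\rho-\delta')/\delta\in[\frac15,7]$. Applying (G3) to $\chi(4\tilde\rho/\delta)\rho$ shows that $\rho/\delta$ has frequency $\omega^3\lambda$ on this set. The claim follows from (G1).
- On $\{\tilde\rho<2\delta\}$ we have $\delta^{-1/2}\chi^+\sqrt{\rho-\delta'}=F(\tilde\rho/\delta')$, where $F(t)=(\delta'/\delta)^{1/2}\chi(t)\sqrt{t-1}$. This function satisfies uniform Gevrey bounds for $t\le2\delta/\delta'$. Since $\delta'\ge1/\lambda$, the claim again follows from (G1).

In particular $a\le a_*$ for large $n$. Apply Lemma 10 to $z^1$ with
$$A_0=\delta^{1/2},\qquad\nu=\omega^3\lambda,\qquad\Lambda=\lambda_{n+1}/\omega.$$
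Call the resulting state $z^2$, and put $w_{n+1}=z^2-\tilde z$. Then $z_{n+1}=z^2+O(\lambda^{-2})$. By (4.2) and (4.3),
$$|S(z_{n+1})|+|\rho(z_{n+1})-\rho^+|\lesssim\lambda_n^{-4/3}+\omega_n^4\,\delta_n^{1/2}\frac{\lambda_n}{\lambda_{n+1}}=o\big(\delta_{n+1}^2\omega_{n+1}^{-3}\big).$$
Together with (4.10), this gives properties 1, 3 and 4 for $n+1$. Property 2 follows as in the first step, because $w_{n+1}$ has frequency $\lambda_{n+1}/\omega$.

Next, write $w_{n+1}-w_n=(z^2-z^1)+(z^1-z^0)$. The first term is $O(\delta^{1/2})$, with gradient $O(\delta^{1/2}\Lambda)$. The second is $O(r)$, with gradient $O(\omega^2\lambda)$. Since $\omega^2\lambda\le\delta^{1/2}\lambda_{n+1}$ by (4.2), we obtain (4.11).

Finally, $\sum_{n\ge n_0}\delta_n^{1/2}\to0$ as $n_0\to\infty$. So property 5 persists if $n_0$ is large enough. This closes the induction.

**Convergence.** By (4.11) and interpolation,
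$$\|w_{n+1}-w_n\|_{C^{\alpha_*}}\lesssim\delta_n^{1/2}\lambda_{n+1}^{\alpha_*}=n^{-2}.$$
Hence $z_n$ converges in $C^{\alpha_*}(\overline\Omega)$ to a field $z=(M,\nabla\psi)$, with $\psi=\bar\psi$ and $z=\bar z$ on $\partial\Omega$. Properties 1, 3 and 4 give $\rho(z)=S(z)=0$. Property 5 gives $\psi_y>0$. By §4.1, $\mathbf u=(\nabla\psi)^\perp$ and $P=P(z)$ solve (1.1). ∎

## 5. Waves with a prescribed profile

**Proof of Theorem 2.** After a vertical translation we may assume $\int_{\mathbb T}\eta=0$. By Theorem 8, it suffices to find a subsolution such that $\bar\psi$ is constant on the bed and on the surface, and $P(\bar z)=g\eta$ on the surface. Let $\mathbf n$ be the unit normal to the surface.

*Step 1: the stress function.* Choose a positive function $j\in C^\infty(\overline\Omega)$, even in $x$, such that $j=(1+\eta'^2)^{-1/2}$ on the surface, $j=1$ near the bed, and $\int_{-d}^{\eta(x)}j\,dy$ is independent of $x$. The last condition is achieved by adding an interior bump with an $x$-dependent coefficient. Put
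$$f(x,y)=\int_y^{\eta(x)}j(x,y')\,dy'.$$
Then $f_y<0$ everywhere. On the surface $f=0$ and $|\nabla f|=1$. Near the bed $f$ depends only on $y$. For $\varphi_1=K^{-2}\cosh(Kf)$ we have
$$D^2\varphi_1=\cosh(Kf)\big[\nabla f\otimes\nabla f+K^{-1}\tanh(Kf)\,D^2f\big].$$
Fix $K$ so large that, throughout $\overline\Omega$, this matrix has distinct eigenvalues and the eigenvector of the smaller one is not vertical. On the surface, $D^2\varphi_1=\mathbf n\otimes\mathbf n$.

Next choose $\varphi_2\in C^\infty(\overline\Omega)$, even in $x$ and zero near the bed, such that
$$D^2\varphi_2=g\eta\,(\mathrm{Id}-2\,\mathbf n\otimes\mathbf n)\qquad\text{on the surface}.$$
To do this, prescribe on the surface
$$\nabla\varphi_2=\Big(g\int_0^x\eta,\ \tfrac12g\eta^2\Big),\qquad\varphi_2=\int_0^x\nabla\varphi_2\cdot(1,\eta')\,dx,\qquad\partial_{\mathbf n}^2\varphi_2=-g\eta.$$
These data are compatible. They are periodic because $\eta$ has mean zero and the second integrand is odd.

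Let $\bar\varphi=N\varphi_1+\varphi_2$ with $N$ large. Then $D^2\bar\varphi$ has smooth eigenvalues $\bar P<\bar P+W$. The eigenspace of $\bar P$ is spanned by $(1,\Theta)$, where $\Theta$ is smooth, and is odd and periodic in $x$. On the surface,
$$\Theta=\eta',\qquad\bar P=g\eta,\qquad W=N-2g\eta.$$
On the bed, $\Theta=\bar P=0$ and $W$ is constant.

*Step 2: the streamlines.* The bed and the surface are integral curves of $dy/dx=\Theta(x,y)$. So the integral curves between them exist for all $x$. They are even in $x$, because $\Theta$ is odd. In particular they take equal values at $x=\pm\pi$, and so they are periodic.

Label each curve by its height $s$ at $x=0$. This defines a function $s\in C^\infty(\overline\Omega)$ with $s_y>0$, and
$$D^2\bar\varphi=\bar P\,\mathrm{Id}+H\,\nabla s\otimes\nabla s,\qquad H=W/|\nabla s|^2>0.$$
The field $T=(\nabla s)^\perp$ is divergence free, and $\operatorname{div}(H\,T\otimes T)+\nabla\bar P=0$. Taking the scalar product with $2T$ gives
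$$|T|^2\,T\cdot\nabla H+T\cdot\nabla(W+2\bar P)=0.$$
The function $W+2\bar P$ is constant on each boundary component. Hence so is $H$.

*Step 3: the stream function.* Let $H_{\min}(s)$ be the minimum of $H$ on the curve with label $s$. It is a positive Lipschitz function on $[-d,\eta(0)]$. Choose a smooth function $G$ with $G'>0$ and $(G')^2\le H_{\min}$, with equality at both endpoints. Put $\bar\psi=G(s)$.

Then $S(\bar z)=0$ and $1+\bar\rho=H/G'(s)^2\ge1$, with equality on $\partial\Omega$. This is the required subsolution, and Theorem 8 gives a $C^{\alpha_*}$ wave with profile $\eta$.

If this wave satisfies Bernoulli's law, then $\eta$ is analytic by Proposition 4. ∎

**Proof of Corollary 3.** (a) Up to reversing the direction of the flow, the weak velocity formulation of [18] is our definition of a $C^\alpha$ wave. The weak height formulation is (2.3) with $B\in C^\alpha$ and $h$ constant on the bed. By [18, §4], the height and stream function formulations are equivalent for every $\alpha>0$.

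For any $\alpha>0$, a solution of the height formulation gives a wave. Indeed, define $u=1/h_s$, $v=h_x/h_s$ and $P=B(s)-\frac12|\mathbf u|^2$. The boundary conditions and the first two equations of (2.1) hold. By Proposition 4, the functions $u,v,\theta,P$ have continuous $x$-derivatives. The first two equations then show that $\theta,P\in C^1$, and so
$$m_x-(P\theta)_s=u_x+\tau P_x+\theta v_x=\tau B_x=0.$$

Conversely, every $C^\alpha$ wave with $\alpha>\alpha_*$ satisfies (2.3), by Theorem 1. For $\alpha\le\alpha_*$, Theorem 2 gives $C^\alpha$ waves with non-analytic profiles. By Proposition 4, these correspond to no solution of the height formulation.

(b) Let $g=0$. Take a smooth, even, non-analytic $\eta$, and let $d>\max|\eta|$. Construct waves with profiles $\eta$ and $-\eta$, using the same $N$. On both surfaces $P=0$, and the velocity is tangential with $u>0$ and length $\sqrt N$.

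Reflect the second wave in the line $y=0$. The two flows then match continuously along $y=\eta(x)$, and together they form a $C^{\alpha_*}$ weak solution in $\mathbb T\times[-d,d]$. Since $v=0$ on $y=\pm d$, repeated reflection in these lines gives a doubly periodic solution with $u>0$. It has a non-analytic streamline, so it violates Bernoulli's law by Proposition 4. ∎

**Remark.** The evenness of $\eta$ is used only to construct the subsolution; Theorem 8 requires no symmetry. Theorem 1 makes no claim about energy flux concentrated on the stagnation set $\{\mathbf u=0\}$.
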